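\documentclass[reqno,tbtags]{amsproc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\B}{\mathbf B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\Large\bf Description of the characters of the infinite quiver Hecke algebras of simply laced affine type}
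\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}\small
\textsc{Abstract.}
We find all indecomposable characters of the inductive limit of the level one cyclotomic quiver Hecke algebras over $\C$, in every simply laced affine type. Where Thoma's list has two sequences of parameters, this list has one sequence for each vertex of the finite Dynkin diagram. The sequences are weighted by the masses of the affine Toda field theory. At every higher level, the same parameters describe exactly the eigenvalues of the principal Heisenberg algebra on indecomposable characters.
\end{quote}

\section*{Introduction}

The purpose of this paper is to prove an analog of Thoma's theorem for all simply laced affine Lie algebras. The theorem joins two subjects. One is the theory of canonical bases and of the algebras that categorify them, due to Lusztig \cite{Lu}, Kashiwara \cite{Kas}, Khovanov and Lauda \cite{KL}, Rouquier \cite{Ro}, and others. The other is the theory of characters of inductive limits and of central measures on branching graphs, created by Thoma \cite{Th} and by Vershik and Kerov \cite{VK1}, \cite{VK2}.

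To a dominant weight $\La$ of an affine Lie algebra $\hat\g$ there corresponds a tower $R^\La_0\to R^\La_1\to\cdots$ of finite-dimensional algebras, the \textit{cyclotomic quiver Hecke algebras}. By a \textit{character} of the limit $R^\La_\infty$ we mean a normalized trace which on each $R_n^\La$ is a nonnegative combination of the traces of simple modules. The simple modules are indexed by the canonical basis of the irreducible $\hat\g$-module $V(\La)$, and their branching is given by the sum $F$ of the Chevalley generators $f_i$. So the problem of describing the characters reads as follows: find all linear functionals on $V(\La)$ that are invariant under $F$ and nonnegative on the canonical basis.

For the Fock module of $\mathfrak{sl}_\infty$, the branching graph is the Young graph, and the answer is the theorem of Edrei \cite{Ed} and Thoma \cite{Th}. The same graph serves the semisimple Hecke algebras \cite{VK3}. At roots of unity, which correspond to affine type $A$, important particular traces were constructed by Wenzl \cite{We}. Other affine relatives of the Edrei--Thoma theorem concern totally positive loops (Lam and Pylyavskyy \cite{LP}) and the graph of $k$-bounded partitions (Lecouvey and Tarrago \cite{LT}). In types $D$ and $E$ we know of no earlier answer to our problem, even a conjectural one. The algebras are not semisimple, and neither the dimensions of their simple modules nor the branching multiplicities are known in closed form. Thus there are no formulas in which one could pass to the limit.

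Let $I$ be the set of vertices of the finite Dynkin diagram, and let $(M_m)_{m\in I}$ be the suitably normalized Perron--Frobenius eigenvector of its adjacency matrix. \textit{Our main theorem says that at level one the indecomposable characters are parameterized by the collections of sequences}
$$
y_{m1}\ge y_{m2}\ge\dots\ge0\quad(m\in I),\qquad \sum_{m,j}M_m\,y_{mj}\le1.
$$
The characters are given by an explicit formula in the power sums of these sequences. The numbers $M_m$ are known as the masses of the affine Toda field theory \cite{Fr}, \cite{FLO}. For $E_8$, for instance, there are eight sequences, and the two smallest masses are in the golden ratio. For an arbitrary nonzero weight $\La$, we prove that each indecomposable character has parameters of this kind and that all parameters occur. We do not describe the set of characters with given parameters at levels greater than one.

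The proof does not depend on the type. We push a given functional to infinity along the affine Weyl group. In the limit only the imaginary part of the canonical basis matters, and by Beck, Chari, Pressley, and Nakajima \cite{BCP}, \cite{BN} this part consists of products of Schur functions. (A related simplification is familiar in type $A$ for blocks with a large core \cite{LM}.) The Edrei--Thoma theorem then supplies the numbers $y_{mj}$. To recover the original functional from them, we use a factorization in the loop group and a Laplace transform. The characters themselves are obtained from Weyl modules by a Perron--Frobenius limit.

Section~1 contains the facts about the finite algebras and the canonical basis that we need. In Section~2 we state and prove the main theorem. Two lemmas on the cyclic element of a simple Lie algebra, which are essentially known, are proved in the Appendix.

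\section{The representation theory of the finite quiver Hecke algebras}

\subsection{The canonical basis. The list of simple modules}
Let $\g=\fn_-\oplus\fh\oplus\fn_+$ be a complex simple Lie algebra of type $A$, $D$, or $E$, with Coxeter number $h$ and highest root $\theta=\sum_{i\in I}n_i\alpha_i$. Put $\fb_\pm=\fh\oplus\fn_\pm$. Fix a Chevalley basis with root vectors $e_\alpha,f_\alpha$. The word ``real'' will refer to the real span of this basis.

The affine algebra $\hat\g$ is the central extension of $\g[t,t^{-1}]$. Our $t$ is the inverse of the customary variable, so that $f_0=te_\theta$ and the $f_i$, $i\in I$, generate
$$
\fm=\fn_-\oplus t\g[t].
$$
Put $\hat I=I\cup\{0\}$, $U=U(\fm)$, and
$$
F=\sum_{i\in\hat I}f_i.
$$
We grade $\fm$ and $U$ by $\deg f_i=1$. Multiplication by $t$ then raises the degree by $h$. A \textit{monomial} is a product of generators $f_i$. Let $\B$ be the canonical basis of $U$, with the quantum parameter set to $1$. It contains $1$ and the $f_i$. For a dominant weight $\La=\sum k_i\La_i$, the irreducible module with highest vector $v_\La$ is $V(\La)=U/\sum_i Uf_i^{k_i+1}$.

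\begin{thm}[Lusztig, Kashiwara]\label{thm:can}
(1) A product of elements of $\B$ is a combination of elements of $\B$ with nonnegative integer coefficients.

(2) The nonzero vectors $bv_\La$, $b\in\B$, form a basis $B(\La)$ of $V(\La)$.

(3) If the weight of $v\in B(\La)$ is extremal, i.e., conjugate to $\La$ under the affine Weyl group, then $\B v\subset B(\La)\cup\{0\}$.
\end{thm}

See \cite[Section 14.4]{Lu} for (1) and (2), and \cite[Proposition 8.2.2]{Kas} for (3). Since the monomials span $U$, part (1) shows that every $b\in\B$ of degree $n$ occurs in $F^n$.

Let $R_n^\La$ be the cyclotomic quiver Hecke algebra over $\C$ on $n$ strands, associated with an orientation of the affine Dynkin diagram \cite{KL}, \cite{Ro}. We use only the following fact about it.

\begin{thm}[Kang--Kashiwara \cite{KK}, Varagnolo--Vasserot \cite{VV}]\label{thm:klr}
The simple $R_n^\La$-modules $D_b$ are indexed by the elements $b\in B(\La)$ of degree $n$. The multiplicity of $D_b$ as a composition factor of the restriction of $D_{b'}$ from $R^\La_{n+1}$ to $R^\La_n$ is the coefficient of $b'$ in $Fb$.
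\end{thm}

\subsection{The imaginary part of the canonical basis}
Write
$$
\fm=\fu_+\oplus\ft\oplus\fu_-,\qquad \fu_+=t\fn_+[t],\quad \ft=t\fh[t],\quad \fu_-=\fn_-[t],
$$
and let $\pr\colon U\to U(\ft)$ be the projection along $\fu_+U+U\fu_-$.

For $m\in I$, let $L_m$ be the $\g$-module whose highest weight is the fundamental weight $\varpi_m$. Let $\la_m$ be its lowest weight and $l_m$ a lowest vector. Let $l_m^*$ be the covector that equals $1$ on $l_m$ and vanishes on the other weight spaces. The basis $(d_m)$ of $\fh$ dual to $(\la_m)$ consists of the negatives of the simple coroots.

\begin{thm}[Beck--Chari--Pressley, Beck--Nakajima]\label{thm:BN}
There are signs $o_m=\pm1$ with the following property. Regard
$$
p_{mk}=(o_mt)^kd_m\qquad(m\in I,\ k\ge1)
$$
as the power sums of $|I|$ sets of variables, and for a collection of partitions $\mu=(\mu^m)_{m\in I}$ let $S_\mu\in U(\ft)$ be the corresponding product of Schur functions. Then $\pr(\B)$ consists of $0$ and all the $S_\mu$.
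\end{thm}

This is the specialization of \cite[Theorem 3.13]{BN}; see also \cite{BCP}. Indeed, each element of the basis constructed there is a product of some $S_\mu$ and two monomials in real root vectors, one on either side. The transition matrix to $\B$ is unitriangular for an order in which the two real parts increase lexicographically, at least one of them strictly. The two sides may be interchanged, because $\B$ is stable under the anti-involution fixing the $f_i$. The overall sign of the power sums is also immaterial, because the substitution $p_k\mapsto(-1)^{k-1}p_k$ permutes the Schur functions.

\subsection{The cyclic element and the masses}
For $u\in\C^*$, let $\tau_u$ be the automorphism of $\g$ with $\tau_uf_i=uf_i$ and $\tau_ue_i=u^{-1}e_i$ for $i\in I$. Viewing elements of $\fm$ as functions of $t$, we have
\begin{equation}\label{eq:tau}
\tau_u\bigl(x(u^ht)\bigr)=u^kx(t),\qquad x\in\fm_k.
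\end{equation}
Put $\zeta=e^{2\pi i/h}$, $\sigma=\tau_\zeta$, and $C=F(1)$. By a theorem of Kostant \cite{Ko}, the centralizer $\fc$ of $C$ in $\g$ is a Cartan subalgebra, and $\sigma$ acts on $\fc$ as a Coxeter element. By \eqref{eq:tau}, the centralizer $\fc_t$ of $F(t)$ is a Cartan subalgebra for every $t\ne0$.

\begin{lem}\label{lem:cox}
(1) Every Borel subalgebra containing $\fc_t$ is opposite both to $\fb_+$ and to $\fb_-$.

(2) If $t\notin\R$, then $\Re\alpha(F(t))\ne0$ for all roots $\alpha$ of $\fc_t$.

(3) There are signs $\eps_m$, $m\in I$, opposite at adjacent vertices, such that for real $t\ne0$ the simple roots of $\fc_t$ can be chosen as follows. If $\eps_mt>0$, then $\Re\alpha_m(F(t))>0$. If $\eps_mt<0$, then $\Re\alpha_m(F(t))=0$, and complex conjugation takes $\alpha_m$ to $-\alpha_m$.
\end{lem}

By (3), the operator $F(\eps_m)$ on $L_m$ has the simple eigenvalue $M_m=\varpi_m(F(\eps_m))$, and its other eigenvalues have smaller real parts. The operator is real and traceless, so $M_m>0$. By (1), the corresponding eigenvector is not killed by $l_m^*$, and the corresponding eigencovector $\rho_m$ does not kill $l_m$. Hence
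\begin{equation}\label{eq:theta}
\Theta_m(s):=l_m^*\bigl(e^{sF(\eps_m)}l_m\bigr)\sim \mathrm{const}\cdot e^{M_ms},\qquad s\to+\infty,
\end{equation}
with a nonzero constant. Normalize $\rho_m$ by $\rho_m(l_m)=1$, and define a real linear form on $\fm$ by
$$
\xi_m(x)=\rho_m\bigl(x(\eps_m)l_m\bigr).
$$

\begin{lem}\label{lem:signs}
We have $o_m=\eps_m$ for all $m$.
\end{lem}

\begin{proof}
Let $U$ act on $L_m$ by evaluation at $t=o_m$. The matrix element $u\mapsto l_m^*(ul_m)$ is the composition of $\pr$ with the specialization $p_{m'k}\mapsto\delta_{mm'}$. By Theorem~\ref{thm:BN} it is nonnegative on $\B$, so $l_m^*(e^{sF(o_m)}l_m)\ge0$ for $s\ge0$.

Suppose that $o_m=-\eps_m$. By Lemma~\ref{lem:cox}(3), the eigenvalues of $F(o_m)$ with the largest real part are the values of $\varpi_m$ and $\varpi_m-\alpha_m$. They are distinct and complex conjugate. Both weights are extremal, so by Lemma~\ref{lem:cox}(1) both exponentials occur in our matrix element. Then it changes sign for large $s$, a contradiction.
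\end{proof}

Let $\fs=\bigoplus_{k\ge1}\fs_k$ be the centralizer of $F$ in $\fm$. It is a commutative algebra, the negative half of the principal Heisenberg algebra. For $a\in\fs$, the number $\xi_m(a)$ is the eigenvalue of $a(\eps_m)$ on $\rho_m$. These numbers can be read off from the Dynkin diagram.

\begin{lem}\label{lem:eig}
The map $a\mapsto(\xi_m(a))_{m\in I}$ is an isomorphism of $\fs_k$ onto the eigenspace (possibly zero) of the adjacency matrix of $I$ with eigenvalue $2\cos(\pi k/h)$. In particular, $\fs_1=\C F$, and $(M_m)$ is a Perron--Frobenius eigenvector.
\end{lem}

We will also need the two classical constructions of level one modules.

\begin{thm}[{\cite[Chapter 14]{Kac}, \cite{FK}}]\label{thm:basic}
(1) If $\La$ has level one, then $V(\La)$ is a free $U(\fs)$-module with generator $v_\La$.

(2) The $\fh$-weights of $V(\La_0)$ form the root lattice $Q$ of $\g$. The space of weight $\la$ is a free $U(\ft)$-module generated by a vector $v^\la\in B(\La_0)$ of extremal weight. For a root $\alpha$ and a vector $w$ of weight $\la-\alpha$,
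$$
\sum_{n\in\mathbb Z}z^n(t^ne_\alpha)w=z^{\la(\alpha^\vee)-1}\exp\Bigl(\sum_{k\ge1}\frac{z^k}{k}\,t^k\alpha^\vee\Bigr)w'(z^{-1}),
$$
where $w'$ is a polynomial whose coefficients are vectors of weight $\la$.
\end{thm}

\section{The characters of the infinite quiver Hecke algebra}

\subsection{The branching graph and the list of characters}
Fix a dominant weight $\La\ne0$. By Theorem~\ref{thm:klr}, the branching graph of the tower $(R^\La_n)$ has vertex set $B(\La)$, and its edge multiplicities are the matrix entries of $F$. A character has the form $\sum_b\phi(b)\operatorname{tr}_{D_b}$ on each $R_n^\La$. We identify it with the linear functional $\phi$ on $V(\La)$. The characters are then the functionals that satisfy
$$
\phi\ge0\ \text{ on }B(\La),\qquad \phi(Fv)=\phi(v),\qquad \phi(v_\La)=1.
$$
They form a compact convex set, isomorphic to the simplex of central measures on the graph \cite{VK2}. Its extreme points are called \textit{indecomposable}.

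Let $\Omega$ be the set of collections $\omega=(y_{mj})_{m\in I,\,j\ge1}$ such that
$$
y_{m1}\ge y_{m2}\ge\dots\ge0,\qquad \sum_{m,j}M_m\,y_{mj}\le1.
$$
It is compact in the topology of coordinatewise convergence. For $\omega\in\Omega$, define a homomorphism $\chi_\omega\colon U(\fs)\to\C$ by
\begin{equation}\label{eq:chi}
\chi_\omega(F)=1,\qquad \chi_\omega(a)=\sum_{m\in I}\xi_m(a)\sum_{j\ge1}y_{mj}^k\quad(a\in\fs_k,\ k\ge2).
\end{equation}
It depends continuously on $\omega$, since $y_{mj}\le1/(jM_m)$. We say that $\phi$ has \textit{eigenvalue} $\chi$ if $\phi(av)=\chi(a)\phi(v)$ for all $a\in\fs$ and $v\in V(\La)$.

\begin{thm}[Description of the characters]\label{thm:main}
(1) Every indecomposable character of $R^\La_\infty$ has eigenvalue $\chi_\omega$ for a unique $\omega\in\Omega$.

(2) Every $\omega\in\Omega$ arises in this way.

(3) If $\La$ has level one, this correspondence is a homeomorphism between the set of indecomposable characters and $\Omega$. The character corresponding to $\omega$ is
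\begin{equation}\label{eq:phi}
\phi_\omega(Pv_\La)=\chi_\omega(P),\qquad P\in U(\fs).
\end{equation}
\end{thm}

\begin{cor}
At level one, the formula $\phi=\int_\Omega\phi_\omega\,d\nu(\omega)$ is a bijection between probability measures on $\Omega$ and characters of $R_\infty^\La$.
\end{cor}

\begin{rem}
For $\g=\mathfrak{sl}_h$, the algebra $R_n^{\La_0}$ is the Hecke algebra of $S_n$ at a primitive $h$th root of unity \cite{BK}. The algebra $\fs$ has a basis of power sums $p_k$, $h\nmid k$, and $\xi_m(p_k)=\sin(\pi mk/h)/\sin(\pi k/h)$. The vertices $m=1$ and $m=h-1$ contribute the familiar terms $\sum\alpha_j^k$ and $(-1)^{k-1}\sum\beta_j^k$.
\end{rem}

Part (1) is proved in Sections 2.2--2.4, and parts (2) and (3) in Section~2.5.

\subsection{Facts from the theory of harmonic functions}
Call a linear functional $\Psi$ on $U$ \textit{harmonic} if $\Psi\ge0$ on $\B$ and $\Psi(Fu)=\Psi(u)$ for all $u$. A character $\phi$ gives the harmonic functional $u\mapsto\phi(uv_\La)$.

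For $x\in U$, let $\|x\|$ be the infimum of the sums of the absolute values of the coefficients over all expansions of $x$ in monomials. This norm is submultiplicative. Since $F^k$ is the sum of all monomials of degree $k$, Theorem~\ref{thm:can}(1) gives
\begin{equation}\label{eq:bound}
|\Psi(xb)|\le\|x\|\,\Psi(b),\qquad x\in U,\ b\in\B,
\end{equation}
for every harmonic $\Psi$. In particular, the harmonic functionals with $\Psi(1)=1$ form a compact set, and $\Psi(1)=0$ implies $\Psi=0$.

The next lemma is the standard argument of Choquet and Deny \cite{CD}, which also underlies the Vershik--Kerov ring theorem.

\begin{lem}\label{lem:CD}
Every indecomposable character has an eigenvalue. If some character has eigenvalue $\chi$, then so does some indecomposable character.
\end{lem}

\begin{proof}
Let $\phi$ be indecomposable and let $a\in\fs$ be real. The functionals $\phi\pm c\,\phi\circ a$ are $F$-invariant, and by \eqref{eq:bound} they are nonnegative on $B(\La)$ for small $c>0$. Hence they are proportional to $\phi$.

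Now let $\phi$ have eigenvalue $\chi$. Write it as an integral of indecomposable characters, with eigenvalues $\chi_x$. For real $a\in\fs$,
$$
\int(\chi_x(a)-\chi(a))^2\,dx=\phi\bigl((a-\chi(a))^2v_\La\bigr)=0,
$$
so $\chi_x=\chi$ almost everywhere.
\end{proof}

\begin{thm}[Edrei \cite{Ed}, Thoma \cite{Th}]\label{thm:ET}
The homomorphisms from the ring of symmetric functions to $\R$ that are nonnegative on all Schur functions are exactly those of the form
$$
p_k\mapsto \sum_jx_j^k-\sum_j(-x'_j)^k+c\,\delta_{k1},
$$
where $x_j,x'_j,c\ge0$ and $\sum_j(x_j+x_j')<\infty$.
\end{thm}

\subsection{Description of the parameters}
In this subsection and the next, $\phi$ is a character with eigenvalue $\chi$. Let $\mathcal K$ be the cone of harmonic functionals $\Psi$ such that $\Psi(au)=\chi(a)\Psi(u)$ for $a\in\fs$. The algebra $U$ acts on functionals by $(x\Psi)(u)=\Psi(ux)$, and the elements of $\B$ preserve $\mathcal K$.

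\begin{lem}\label{lem:limit}
There are a functional $\Psi\in\mathcal K$ with $\Psi(1)=1$ and a homomorphism $\eta\colon U(\ft)\to\C$ such that
$$
\fu_-\Psi=0,\qquad x\Psi=\eta(x)\Psi\quad(x\in U(\ft)).
$$
Moreover, $\Psi(b)\ge\eta(\pr b)\ge0$ for all $b\in\B$.
\end{lem}

\begin{proof}
For a positive real root $\beta$ of $\hat\g$, let $f_\beta\in\fm$ be a root vector of weight $-\beta$. For $w$ in the affine Weyl group, put $N(w)=\{\beta>0: w^{-1}\beta<0\}$. We first construct a nonzero $\Psi_w\in\mathcal K$, of the form $u\mapsto\phi(uv)$ with $v\in V(\La)$, that is killed by $f_\beta$ for all $\beta\in N(w)$.

For $w=1$ take $v=v_\La$. Suppose that $\Psi_w$ is constructed and $w^{-1}\alpha_i>0$, so that $N(s_iw)=\{\alpha_i\}\cup s_iN(w)$. Since $f_i$ is locally nilpotent on $V(\La)$, there is a largest $r$ with $f_i^r\Psi_w\ne0$. Put $\Psi_{s_iw}=f_i^r\Psi_w$. It is killed by $f_i$. Let $\beta\in N(w)$ and $s_i\beta=\beta+c\alpha_i$. Since $\hat\g$ is simply laced, $\beta$ and $s_i\beta$ are the two ends of an $\alpha_i$-string of roots.

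If $c\ge0$, then $(\ad f_i)^cf_\beta$ is a nonzero multiple of $f_{s_i\beta}$ and $(\ad f_i)^{c+1}f_\beta=0$. Therefore
$$
0=f_i^{r+c}f_\beta\Psi_w=\binom{r+c}{c}\bigl((\ad f_i)^cf_\beta\bigr)f_i^r\Psi_w.
$$
If $c<0$, then each root $\beta-j\alpha_i$ of the string is positive and is made negative by $w^{-1}$, so it lies in $N(w)$. Hence all the elements $(\ad f_i)^jf_{s_i\beta}$ kill $\Psi_w$. In both cases $f_{s_i\beta}\Psi_{s_iw}=0$, which completes the induction.

If $w$ is a suitable large translation, then $N(w)$ contains any prescribed finite set of the roots that correspond to the vectors $t^kf_\alpha\in\fu_-$. So any limit point of the functionals $\Psi_w/\Psi_w(1)$ along such translations is killed by $\fu_-$. Thus the closed cone $\mathcal K_0=\{\Psi\in\mathcal K:\fu_-\Psi=0\}$ is nonzero.

If $b\in\B$ has $\fh$-weight zero, then $b-\pr b\in U\fu_-$. By Theorem~\ref{thm:BN}, each $S_\mu$ therefore acts on $\mathcal K_0$ in the same way as some element of $\B$. Since $[\ft,\fu_-]\subset\fu_-$, it preserves $\mathcal K_0$.

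A continuous linear operator $S$ that preserves a nonzero cone with a compact base has an eigenvector in this cone: apply the Schauder--Tychonoff theorem to the normalization of $1+S$. The vectors of the cone with the same eigenvalue form a cone of the same kind, which is preserved by the other $S_\mu$. Treating the $S_\mu$ one after another and using compactness, we get a common eigenvector $\Psi\in\mathcal K_0$ with $\Psi(1)=1$. This defines $\eta$. Finally, $\Psi(b)=\eta(\pr b)$ if $b$ has $\fh$-weight zero, and $\pr b=0$ otherwise.
\end{proof}

We fix such $\Psi$ and $\eta$.

\begin{lem}\label{lem:param}
There is $\omega=(y_{mj})\in\Omega$ such that $\eta(p_{mk})=\sum_jy_{mj}^{hk}$ for all $m$ and $k$.
\end{lem}

\begin{proof}
We have $\eta(S_\mu)\ge0$ for all $\mu$. So for each $m$, Theorem~\ref{thm:ET} gives parameters $x_{mj},x'_{mj},c_m$.

In the degree completion of $U$, the element $e^{sF}$ factors as a product of three exponentials, of series in $\fu_+$, $\ft$, and $\fu_-$. The middle factor is $\pr e^{sF}$. Hence
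$$
\pr e^{sF}=\exp\sum_{m,k}q_{mk}s^{hk}p_{mk}
$$
for some numbers $q_{mk}$. Here $q_{m1}>0$, because every element of $\B$ of degree $h$ occurs in $F^h$. Put $T_m(z)=\exp\sum_kq_{mk}z^k$. The specialization $p_{m'k}\mapsto\delta_{mm'}$ gives $T_m(s^h)=\Theta_m(s)$. Thus $T_m$ is a nonconstant entire function of order at most $1/h<1$, and so it has a zero.

As formal power series,
$$
\eta(\pr e^{sF})=\prod_m\Bigl(e^{c_mq_{m1}s^h}\prod_jT_m(x_{mj}s^h)\prod_j\frac1{T_m(-x'_{mj}s^h)}\Bigr).
$$
Every subproduct has the form $\eta'(\pr e^{sF})$ with $\eta'$ nonnegative on the $S_\mu$. So it has nonnegative coefficients and constant term $1$. By Lemma~\ref{lem:limit}, the whole product is dominated coefficientwise by $\Psi(e^{sF})=e^s$. Hence every subproduct is also dominated by $e^s$, and in particular it is entire.

This forces $c_m=0$ and $x'_{mj}=0$. Put $y_{mj}=x_{mj}^{1/h}$. Every finite product of the functions $\Theta_m(y_{mj}s)$ is at most $e^s$ for $s\ge0$, and \eqref{eq:theta} gives $\sum M_my_{mj}\le1$.
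\end{proof}

\subsection{A formula for the eigenvalue}
We now show that $\eta$ determines $\chi$. Evaluation at $t=1$ identifies $\fm_k$ with the eigenspace of $\sigma$ in $\g$ with eigenvalue $\zeta^k$. So for $x\in\g$ and $k\ge1$ we may define $x[k]\in\fm_k$ by
$$
x[k](1)=\sum_{j=0}^{h-1}\zeta^{-jk}\sigma^jx.
$$
Let $Q'$ be the coroot lattice of $\fc$. The elements $\kappa[k]$, $\kappa\in Q'$, span $\fs_k$. Put
$$
X_\kappa(z)=\exp\sum_{k\ge1}\chi(\kappa[k])\frac{z^k}k.
$$

\begin{lem}\label{lem:mero}
For $\kappa\in Q'$, the series $X_\kappa$ is the Taylor series of a meromorphic function on $\C$.
\end{lem}

\begin{proof}
Let $G$ be the simply connected group of $\g$, with subgroups $N_-\subset B_-$. The exponentials of elements of the completion of $\fm$ form the group $\{g\in G(\C[[t]]): g(0)\in N_-\}$, which thus lies in the completion of $U$. For such $g$, with homogeneous components $g_k\in U$, put $\Psi_g(z)=\sum_k\Psi(g_k)z^k$.

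Let $g_\kappa=\exp\sum_k\kappa[k]/k$. Then $\Psi_{g_\kappa}=X_\kappa$. By \eqref{eq:tau},
$$
\tau_u\bigl(g_\kappa(u^h)\bigr)=\prod_{j=0}^{h-1}(1-\zeta^{-j}u)^{-\sigma^j\kappa},
$$
where elements of $Q'$ are regarded as cocharacters. Hence $g_\kappa\in G(A)$, where $A=\C[t,(1-t)^{-1}]$.

We use two facts about Chevalley groups over the Euclidean ring $\C[t]$ (see \cite[\S8, Theorem 18 and its corollaries]{St}). First, $G(\C(t))=G(\C[t])B_-(\C(t))$. Second, $G(\C[t])$ is generated by root elements.

By the first fact, $g_\kappa=gb$ with $g\in G(\C[t])$, and then $b\in B_-(A)$. We may assume that $b(0)=1$. The units of $A$ equal to $1$ at $t=0$ are the powers of $1-t$. So $b=\prod_m(1-t)^{r_md_m}\cdot n$, with $r_m\in\mathbb Z$ and $n\in N_-(\C[[t]])$. Lemmas \ref{lem:limit} and \ref{lem:param} give
$$
X_\kappa(z)=\Psi_g(z)\prod_{m,j}\bigl(1-\eps_my_{mj}^hz^h\bigr)^{r_m}.
$$
By the second fact, and since $g(0)\in N_-$, we can write $g=e^{x_1}\cdots e^{x_N}$ with $x_i\in\fm$: it suffices to move the constant root elements to the right end. If $x_{ik}$ are the homogeneous components of $x_i$, then for all $r>0$
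$$
\sum_k\|g_k\|r^k\le\exp\sum_{i,k}\|x_{ik}\|r^k<\infty.
$$
By \eqref{eq:bound}, $\Psi_g$ is entire.
\end{proof}

\begin{thm}[A formula for the eigenvalue]\label{thm:formula}
With $\omega$ as in Lemma~\ref{lem:param}, we have $\chi=\chi_\omega$.
\end{thm}

\begin{proof}
Define a real linear form $\Delta$ on $\fm$ by
$$
\Delta(x)=\Psi(x)-\sum_{m,j}\xi_m(x)\,y_{mj}^k,\qquad x\in\fm_k.
$$
We must show that $\Delta$ vanishes on $\fs_k$ for $k\ge2$. It vanishes on $\fu_-$, and by Lemmas \ref{lem:signs} and \ref{lem:param} it vanishes on $\ft$. For $x\in\g$ put
$$
D_x(z)=\sum_{k\ge1}\Delta(x[k])z^k.
$$
This series is linear in $x$, and $D_x=0$ for $x\in\fb_-$.

\smallskip
1. \textit{For $\kappa\in Q'$, the function $D_\kappa(z)/z$ is meromorphic on $\C$, with simple poles and integer residues.}

Choose $u_m$ with $u_m^h=\eps_m$. By \eqref{eq:tau}, there is a weight $\nu_m$ of $\fc$ in $L_m$ such that $\xi_m(a)=u_m^k\nu_m(a(1))$ for $a\in\fs_k$. Therefore $D_\kappa(z)/z$ is the logarithmic derivative of
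$$
X_\kappa(z)\prod_{m,j}\prod_{i=0}^{h-1}\bigl(1-\zeta^{-i}u_my_{mj}z\bigr)^{\nu_m(\sigma^i\kappa)}.
$$
This function is meromorphic by Lemma~\ref{lem:mero} and the convergence of $\sum y_{mj}$.

\smallskip
2. \textit{Let $x$ be a root vector of $\fc$ with root $\alpha$, and let $c=\alpha(C)$. Then $D_x$ converges near $0$ and extends holomorphically to the half-plane $\Pi_\alpha=\{z:\Re(c/z)<0\}$, where}
\begin{equation}\label{eq:half}
|D_x(z)|\le \mathrm{const}\cdot|\Re(c/z)|^{-1}.
\end{equation}

We have $[F,x[k]]=c\,x[k+1]$ and $c\neq0$. So $\|x[k]\|$, and hence $\Delta(x[k])$, grow at most exponentially. Consider the entire function
$$
\gamma(s)=\sum_{n\ge0}\frac{(-cs)^n}{n!}\Delta(x[n+1])=\Delta\bigl(e^{-s\ad F}x[1]\bigr).
$$
Since $\Psi(Fu)=\Psi(u)$ and $\rho_mF(\eps_m)=M_m\rho_m$, it equals
$$
e^{-s}\Psi\bigl(x[1]e^{sF}\bigr)-\sum_{m,j}y_{mj}\,\rho_m\Bigl(x[1](\eps_m)\,e^{sy_{mj}(F(\eps_m)-M_m)}l_m\Bigr).
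$$
For $s\ge0$, the first term is bounded by $\|x[1]\|$, in view of \eqref{eq:bound}. The sum is bounded by $\mathrm{const}\cdot\sum y_{mj}$, because $F(\eps_m)$ is semisimple and the real parts of its eigenvalues do not exceed $M_m$. Thus $\gamma$ is bounded on $[0,\infty)$. Termwise integration gives
$$
D_x(z)=-c\int_0^\infty e^{cs/z}\gamma(s)\,ds
$$
when $-\Re(c/z)$ is large. The integral provides the extension and the estimate.

\smallskip
3. \textit{Let $z_0\ne0$, and let $\kappa\in\fc$ be killed by all roots $\alpha$ with $\Re(\alpha(C)/z_0)=0$. Then $D_\kappa$ is a linear combination of the $D_x$, where $x$ runs over root vectors with $z_0\in\Pi_\alpha$.}

The span $\fn'$ of these root vectors is the nilradical of a parabolic subalgebra $\mathfrak p\supset\fc$, and $\kappa$ is central in $\mathfrak p/\fn'$. Choose a Borel subalgebra $\fb'$ with $\fc\subset\fb'\subset\mathfrak p$. By Lemma~\ref{lem:cox}(1), $\fb'\cap\fb_-$ is a Cartan subalgebra. So it equals $\Ad(n)\fc$ for some $n$ in the unipotent group of $\fb'$. Since $\Ad(n)\kappa-\kappa\in\fn'$, we get $\kappa\in\fn'+\fb_-$, as required.

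\smallskip
4. \textit{The functions $D_\kappa$, $\kappa\in\fc$, are entire.}

Fix $z_0\ne0$. By Step~1, it suffices to show that the residue of $D_\kappa(z)/z$ at $z_0$ vanishes. This residue is linear in $\kappa$, and by Step~2 it vanishes for the elements $\kappa$ considered in Step~3. It remains to treat $\kappa=\alpha^\vee$, where $\Re(\alpha(C)/z_0)=0$.

Put $u=1/z_0$ and $t_0=u^h$, so that $\tau_uF(t_0)=uC$. By Lemma~\ref{lem:cox}(2),(3), the number $t_0$ is real and the element $\tau_u^{-1}\kappa$ is purely imaginary. By \eqref{eq:tau}, the value of $z_0^k\kappa[k]$ at $t_0$ is $h$ times the component of $\tau_u^{-1}\kappa$ in an eigenspace of $\sigma$. These eigenspaces are spanned by real vectors. So $z_0^k\kappa[k]$ is purely imaginary for all $k$, and $D_\kappa$ is purely imaginary on the line $\R z_0$. Hence the residue is purely imaginary. By Step~1 it is an integer, so it is zero.

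\smallskip
5. By Lemma~\ref{lem:cox}(2), the boundaries of the half-planes $\Pi_\alpha$ lie in the set $\{z^h\in\R\}$. Apply Step~3 and \eqref{eq:half} in each of the $2h$ complementary sectors. We obtain
$$
|D_\kappa(re^{i\vartheta})|\le \mathrm{const}\cdot r/|\sin h\vartheta|.
$$
So the mean of $|D_\kappa|^{1/2}$ over the circle of radius $r$ is $O(r^{1/2})$. This function is subharmonic, whence $D_\kappa(z)=O(|z|)$. By Liouville's theorem $D_\kappa$ is linear, that is, $\Delta(\kappa[k])=0$ for $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The existence of $\omega$ follows from Lemma~\ref{lem:CD} and Theorem~\ref{thm:formula}. Suppose that $\chi_\omega=\chi_{\omega'}$. For $y>0$, let $n_m(y)$ be the difference of the multiplicities of $y$ in the $m$th sequences of $\omega$ and $\omega'$. If these numbers are not all zero, take the largest $y$ for which the vector $(n_m(y))_{m\in I}$ is nonzero.

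Let $(z_m)$ be an eigenvector of the adjacency matrix. Its eigenvalue is $2\cos(\pi k/h)$ for infinitely many $k$. For these $k\ge2$, Lemma~\ref{lem:eig} gives $\sum_{y'}(y')^k\sum_mz_mn_m(y')=0$. Letting $k\to\infty$, we get $\sum_mz_mn_m(y)=0$. The eigenvectors span $\C^I$, a contradiction.
\end{proof}

\subsection{Realization of the characters}
We construct the characters inside Weyl modules. The finite dimensionality and the tensor product property of these modules will be used in the following form. Let $L_m(c)$ denote the module $L_m$ on which $\g[t]$ acts by evaluation at $t=c$.

\begin{thm}[Chari--Pressley \cite{CP}; see also \cite{CFK}]\label{thm:weyl}
Let $t_1,\dots,t_N$ be distinct numbers, and let $m_1,\dots,m_N\in I$. Let $E$ be a right $\g[t]$-module generated by a vector $\psi\ne0$ such that $\dim\psi U(\g)<\infty$ and
$$
\psi\cdot\fn_+[t]=0,\qquad \psi\cdot t^ka=\sum_j\la_{m_j}(a)t_j^k\,\psi\quad(a\in\fh,\ k\ge0).
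$$
Then $E$ is finite-dimensional, and
$$
\bigotimes_jL_{m_j}(t_j)\subset E^*\subset\bigotimes_jW_j.
$$
Here $W_j$ is a finite-dimensional module killed by $(t-t_j)^n\g[t]$ for large $n$. It has the same set of weights as $L_{m_j}$, and its extremal weights have multiplicity one.
\end{thm}

\begin{thm}\label{thm:real}
For $\La=\La_0$ and every $\omega\in\Omega$, the functional \eqref{eq:phi} is a character.
\end{thm}

\begin{proof}
Only the nonnegativity needs proof. By continuity, it suffices to consider a dense subset of $\Omega$. We may therefore assume that $\omega$ has finitely many nonzero coordinates $y_1,\dots,y_N$, attached to vertices $m_1,\dots,m_N$, that they are distinct, and that
$$
\sum_jM_{m_j}y_j=1,\qquad \la:=\sum_j\la_{m_j}\in Q.
$$
Indeed, these conditions can be achieved by truncating $\omega$, perturbing it, and adding many small coordinates.

Put $t_j=\eps_{m_j}y_j^h$. Define $\eta\colon U(\ft)\to\C$ by $\eta(t^ka)=\sum_j\la_{m_j}(a)t_j^k$. Then $\eta(p_{mk})=\sum_{j:\,m_j=m}y_j^{hk}$, so $\eta(S_\mu)\ge0$ for all $\mu$. Using Theorem~\ref{thm:basic}(2), define a functional $\psi$ on $V(\La_0)$ by
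$$
\psi(xv^\la)=\eta(x),\qquad x\in U(\ft),
$$
and let it vanish on the other $\fh$-weight spaces. Let $E$ be the space of functionals $\psi\circ u$, $u\in U(\g[t])$.

For a positive root $\alpha$ and a vector $w$ of weight $\la-\alpha$, the same theorem gives
$$
\sum_nz^n\psi\bigl((t^ne_\alpha)w\bigr)=z^{\la(\alpha^\vee)-1}\prod_j(1-t_jz)^{-\la_{m_j}(\alpha^\vee)}\,\psi\bigl(w'(z^{-1})\bigr).
$$
The product over $j$ is a polynomial of degree $-\la(\alpha^\vee)$. So only negative powers of $z$ occur, that is, $\psi\circ\fn_+[t]=0$. The module $V(\La_0)$ is a direct sum of finite-dimensional irreducible $\g$-modules, and the restriction of $\psi$ to each summand is zero or a highest covector of one fixed weight. Hence $\psi$ generates a finite-dimensional $\g$-module. Thus Theorem~\ref{thm:weyl} applies to $E$, and $E=\psi\circ U(\fu_-)$.

Next, $\psi\ge0$ on $B(\La_0)$. Indeed, comparing weights, we see that every element of $\psi\circ U(\fu_-)$ kills $\fu_-v^\la$. It follows that $\psi(uv^\la)=\eta(\pr u)$ for all $u\in U$. The space of weight $\la$ lies in $Uv^\la$. So, by Theorem~\ref{thm:can}(3), each element of $B(\La_0)$ of this weight is $bv^\la$ for some $b\in\B$. By Theorem~\ref{thm:BN}, $\eta(\pr b)\ge0$.

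By \eqref{eq:tau}, the eigenvalues of $F$ on $W_j$ are $y_j$ times the values of the weights of $W_j$ at $F(\eps_{m_j})$. Theorem~\ref{thm:weyl} now shows that $1=\sum_jM_{m_j}y_j$ is an algebraically simple eigenvalue of $F$ on $E$, and that the other eigenvalues have real parts less than $1$. On the corresponding eigenline, an element $a\in\fs_k$ acts by $\sum_j\xi_{m_j}(a)y_j^k=\chi_\omega(a)$. By Theorem~\ref{thm:basic}(1), this line is $\C\phi_\omega$.

The functionals $\psi\circ x$, where $x$ runs over the monomials, span $E$. So one of them has a nonzero component on this line. For this $x$,
$$
\lim_{s\to+\infty}e^{-s}\,\psi\circ x\circ e^{sF}=c\,\phi_\omega,\qquad c\ne0.
$$
The left-hand side is nonnegative on $B(\La_0)$. Since $\phi_\omega(v_{\La_0})=1$, we get $c>0$ and $\phi_\omega\ge0$ on $B(\La_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2),(3)]
Let $\Sigma(\La)$ be the set of eigenvalues of characters of $R_\infty^\La$. It is closed, by compactness. By Theorems \ref{thm:formula} and \ref{thm:real},
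$$
\Sigma(\La)\subset\Sigma(\La_0)=\{\chi_\omega:\omega\in\Omega\}.
$$
In view of Lemma~\ref{lem:CD}, part (2) asserts that this inclusion is an equality. If $\La_i$ occurs in $\La$, then $V(\La_i)$ is a quotient of the $U$-module $V(\La)$, and so $\Sigma(\La_i)\subset\Sigma(\La)$. It remains to treat $\La=\La_i$ with $i\in I$.

If $n_i=1$, a diagram automorphism takes $0$ to $i$. It preserves $F$ and $\B$, so it maps $\Sigma(\La_0)$ onto $\Sigma(\La_i)\subset\Sigma(\La_0)$. As it has finite order, the two sets coincide.

Let $n_i\ge2$. Let $w$ be the longest element of the subgroup generated by the $s_j$, $j\in\hat I\setminus\{i\}$, and let $v\in B(\La_0)$ have weight $w\La_0$. Then $f_jv=0$ for $j\ne i$. The root $w\alpha_i$ contains $\alpha_i$ with coefficient $1<n_i$. So it is smaller than the null root, and it contains $\alpha_0$ with coefficient at most $1$. Hence $(w\La_0)(\alpha_i^\vee)\le1$ and $f_i^2v=0$. Consequently, whenever $\phi_\omega(v)\ne0$, the formula
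$$
uv_{\La_i}\mapsto\phi_\omega(uv)/\phi_\omega(v)
$$
defines a character of $R_\infty^{\La_i}$ with eigenvalue $\chi_\omega$.

Write $v=Pv_{\La_0}$, with $P\in U(\fs)$ nonzero and homogeneous. On the part of $\Omega$ where $y_{mj}=0$ for $j>N$, the function $\phi_\omega(v)=\chi_\omega(P)$ is a polynomial in the coordinates. For large $N$ this polynomial is nonzero, by Lemma~\ref{lem:eig} and the algebraic independence of power sums. So $\phi_\omega(v)\ne0$ on a dense subset of $\Omega$. This proves (2).

At level one, a character with eigenvalue $\chi_\omega$ must equal $\phi_\omega$, by Theorem~\ref{thm:basic}(1). Thus $\omega\mapsto\phi_\omega$ is a continuous bijection from the compact space $\Omega$ onto the set of indecomposable characters. This proves (3).
\end{proof}

\section{Appendix. General information on the cyclic element}

The facts below go back to Coxeter and Kostant \cite{Ko}. Their relation to the Toda masses was found by Freeman \cite{Fr} and by Fring, Liao, and Olive \cite{FLO}. The dominant eigenvalues of the cyclic element in the fundamental modules are studied by Masoero, Raimondo, and Valeri \cite{MRV}. We include proofs of the statements in the form used above.

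\subsection{Transversality}
We prove Lemma~\ref{lem:cox}(1). Since $\tau_u$ preserves $\fb_\pm$, we may take $t=1$. Let $\fb'$ be a Borel subalgebra containing $\fc$. By the Bruhat decomposition, $\fb'=\Ad(nw)\fb_+$, where $n\in\exp\fn_+$ and $w$ is in the Weyl group. The element $\Ad(n^{-1})C$ lies both in $\sum_{i\in I}f_i+\fb_+$ and in $\Ad(w)\fb_+$. So $\Ad(w)\fb_+$ contains all the $f_i$, $i\in I$, and $w$ is the longest element. Thus $\fb'$ is opposite to $\fb_+$.

The element $\sum_{i\in I}n_ie_i+f_\theta$ commutes with $C$, so it also lies in $\fb'$. The same argument applied to it shows that $\fb'$ is opposite to $\fb_-$.

\subsection{The Coxeter plane}
We prove Lemma~\ref{lem:cox}(2),(3). For $\mathfrak{sl}_2$ the roots take the values $\pm2\sqrt t$ at $F(t)$, and the assertions are clear. Let $h>2$.

By \eqref{eq:tau}, the element $F(u^h)$ is conjugate to $uC$. Take real parts with respect to the real span of the coroots of $\fc$. Since $\sigma C=\zeta C$, the map $u\mapsto\Re(uC)$ identifies $\C$ with the Coxeter plane of $\sigma$. We use the classical description of this plane \cite[Chapter V, \S6.2]{Bo}. The root hyperplanes meet it along $2h$ half-lines. Two consecutive half-lines lie in the closure of one Weyl chamber, and the simple roots vanishing on them form the two classes of the bipartition of $I$.

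Let $t=u^h$ be real. Our real form is split, so complex conjugation acts on the roots of $\fc_t$ by an element $w$ of the Weyl group, and $(w\alpha)(F(t))=\overline{\alpha(F(t))}$. The set of root values is invariant under multiplication by $\zeta$, so $w\ne1$. As $w$ fixes the real part of $F(t)$, this real part is singular. Hence the $2h$ half-lines $\{u^h\in\R\}$ are exactly the singular ones. This gives (2), the signs $\eps_m$, and the assertions about real parts in (3).

The element $w$ lies in the group generated by the commuting reflections $s_m$ with $\eps_mt<0$. Each of the corresponding values $\alpha_m(F(t))$ is imaginary and nonzero. So $w$ is the product of all these reflections, which completes the proof of (3).

\subsection{The eigenvectors of the Dynkin diagram}
We prove Lemma~\ref{lem:eig}. Use the chamber of $\fc$ that contains $\Re(uC)$ for $0<\arg u<\pi/h$. For $a\in\fs_k$, formula \eqref{eq:tau} gives
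$$
\xi_m(a)=\begin{cases}\varpi_m(a(1))&\text{if }\eps_m=1,\\ e^{\pi ik/h}\varpi_m(a(1))&\text{if }\eps_m=-1.\end{cases}
$$
So the map of the lemma is injective.

Let $a$ be real and $\eps_m=-1$. Complex conjugation takes $\varpi_m$ to $\varpi_m-\alpha_m$. Summing over the neighbors $m'$ of $m$, we get
$$
\sum_{m'}\xi_{m'}(a)=(2\varpi_m-\alpha_m)(a(1))=2\Re\varpi_m(a(1))=2\cos\frac{\pi k}h\cdot\xi_m(a).
$$
The case $\eps_m=1$ is treated in the same way, starting from $t=-1$. Finally, $\dim\fs_k$ is the multiplicity of $\zeta^k$ as an eigenvalue of the Coxeter element. This equals the multiplicity of $2\cos(\pi k/h)$ as an eigenvalue of the adjacency matrix, so the map is onto.

\end{document}
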